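\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Inviscid limit of the Camassa--Holm equation]{Sharp regularity and multifractal scaling in the inviscid limit of the Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the small-scale behavior of the periodic viscous Camassa--Holm equation, uniformly in the viscosity $\nu$ and through arbitrarily many wave-breaking events. For an open and dense set of smooth data, the solutions are bounded in $C^{3/5}$ on every finite time interval, independently of $\nu$. If the inviscid solution breaks, this exponent is optimal and the maximal slope is exactly of order $\nu^{-1/4}$. For smooth Gaussian data we compute the exponents of the time-averaged structure functions of all orders $p>0$. In the range $\nu^{3/5}\le\ell\ll1$ they are
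\[
\zeta_p=\min_{n=0,1,2,\dots}\frac{(n+1)p+n(n+5)/2}{2n+1}.
\]
We also compute the growth exponents of all moments of the slope. The function $\zeta_p$ has infinitely many linear branches, whereas its analogue for the Burgers equation has two. The $C^{3/5}$ cusp governs the orders $6\le p\le 11$. The proofs compare the distribution of energy over slopes with the distribution of a breaking-time function attached to the viscous flow.

\noindent{\it Keywords}: Camassa--Holm; Wave breaking; Vanishing viscosity; H\"older regularity; Intermittency
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the viscous Camassa--Holm (CH) equation on $\T=\mathbb R/\mathbb Z$:
\begin{equation}\label{CH}
u_t+uu_x+P_x=\nu u_{xx},\qquad P-P_{xx}=u^2+\tfrac12u_x^2+2\gamma u,\qquad u(\cdot,0)=u_0 .
\end{equation}
Here $\gamma\in\mathbb R$ is fixed and $0<\nu\le1$. Every smooth datum has a global smooth solution, denoted by $u^\nu$. For $\nu=0$, \eqref{CH} is the shallow water model of \cite{CH}. Its smooth solution lives up to a time $T_*\le\infty$, and if $T_*<\infty$ the slope is unbounded on $[0,T_*)$; see \cite{CE}.

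Kim, Kwon and Yoon \cite{KKY} found an open set of data on the line for which the first singularity is a $C^{3/5}$ cusp. Their result has been extended to other nonlocal equations in \cite{KKS}. After $T_*$ there are two standard continuations. For the conservative one \cite{BC1}, generic singularities are $C^{2/3}$ curves and isolated $C^{3/5}$ points; see Li and Zhang \cite{LZ} and the recent works \cite{ACHS,KK}. Viscosity selects the dissipative one \cite{XZ,BC2}, whose uniqueness on the line is treated in \cite{Ja,Gr}. The classical estimates that are uniform in $\nu$ are those of Xin and Zhang \cite{XZ}: the $H^1$ bound, an upper bound for $u_x$, and space-time integrability of $|u_x|^p$ for $p<3$. The uniform H\"older exponent that they give is $1/2$.

This leaves two questions. Does the exponent $3/5$ control the solution for all time, uniformly in the viscosity? And which scaling laws does the equation produce once breaking has set in? For the Burgers equation both answers are known. The $C^{1/3}$ pre-shock, whose viscous smoothing is described in \cite{CG}, turns at once into a jump, and the structure functions then have the exponents $\min\{p,1\}$; see \cite{Bo}. We answer both questions for \eqref{CH}.

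\subsection{A hierarchy of cusps}
We first explain the exponents informally. Let
\[
m_0:=u_0-u_0''+\gamma
\]
be the initial momentum. We shall see that the breaking time $\tau(a)$ of the particle starting at $a$ has derivative comparable to $-m_0(a)$. Suppose that $|m_0|\lesssim\delta^{n-1}$ on an interval of length $\delta$. Its particles then break within a time $\delta^n$ of one another. Shortly before, they carry energy $\delta$ at slope $\delta^{-n}$, so they form a front of width $\delta^{2n+1}$ and height $\delta^{n+1}$. This is a cusp of exponent
\[
\alpha_n:=\frac{n+1}{2n+1},
\]
and viscosity should cut it off at $\delta=\nu^{1/(3n+2)}$. For random data, a given point of space-time should lie in such a front with probability $\delta^{n(n+5)/2}$. This suggests the definitions
\begin{equation}\label{exps}
\zeta_p:=\min_{n\ge0}\frac{(n+1)p+n(n+5)/2}{2n+1},\qquad
\xi_p:=\max_{n\ge0}\frac{np-n(n+5)/2}{3n+2},
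\end{equation}
where $n$ is an integer. Put $k_n:=1+n(n-1)/2$. Both functions vanish at $p=0$ and are piecewise linear. Their corners, indexed by $n\ge1$, are
\begin{equation}\label{corners}
\zeta_p=p+1-k_n\ \text{ at }p=n^2+2,\qquad
\xi_p=\tfrac12(k_n-1)\ \text{ at }p=n+2+\tfrac32(k_n-1).
\end{equation}
Thus $\zeta_p$ equals $p$ on $[0,3]$, $(2p+3)/3$ on $[3,6]$, $(3p+7)/5$ on $[6,11]$, and $(4p+12)/7$ on $[11,18]$. For large $p$ it is $(p+\sqrt p)/2+O(1)$.

\subsection{Assumptions on the initial data}
For an integer $n\ge2$ we consider the condition
\begin{equation}\label{Hn}
u_0\in C^\infty(\T),\qquad |m_0|+|m_0'|+\dots+|m_0^{(n-1)}|>0\quad\text{on }\T .
\end{equation}
For $n=2$ it says that the zeros of $m_0$ are simple. This condition is open in the $C^3$ topology, and it is dense by Sard's theorem. Every analytic datum with $m_0\not\equiv0$ satisfies \eqref{Hn} for some $n$. We write $[\,\cdot\,]_{C^\alpha}$ for the H\"older seminorm on $\T$.

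\begin{theorem}\label{thm1}
Assume \eqref{Hn} and let $T>0$. There is $C$ such that for all $0<\nu\le1$ and $0\le t\le T$,
\begin{equation}\label{unif}
[u^\nu(\cdot,t)]_{C^{\alpha_n}}\le C,\qquad \|u^\nu_x(\cdot,t)\|_{L^\infty}\le C\nu^{-n/(3n+2)} .
\end{equation}
If $n=2$ and $T>T_*$, then for $3/5\le\alpha\le1$ and all small $\nu$,
\begin{equation}\label{sharp}
C^{-1}\nu^{-(5\alpha-3)/8}\le\sup_{0\le t\le T}[u^\nu(\cdot,t)]_{C^\alpha}\le C\nu^{-(5\alpha-3)/8}.
\end{equation}
In this case every uniform limit point of $u^\nu$ as $\nu\to0$ belongs to $L^\infty(0,T;C^{3/5})$, and to no $L^\infty(0,T;C^\alpha)$ with $\alpha>3/5$.
\end{theorem}

The proof is given at the end of Section~\ref{sec3}. No closeness to a profile is assumed, and cusps may form, merge or occur simultaneously. The rate \eqref{sharp} is the blow-up rate $(T_*-t)^{-(5\alpha-3)/2}$ of \cite{KKY}, stopped at $T_*-t=\nu^{1/4}$.

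\subsection{Multifractal scaling for random data}
Let
\begin{equation}\label{gauss}
u_0(x)=\bar u(x)+\sum_{k\ge0}b_k\,(g_k\cos2\pi kx+g_k'\sin2\pi kx).
\end{equation}
Here $\bar u\in C^\infty(\T)$ is deterministic, $g_k,g_k'$ are independent standard normal variables, and the numbers $b_k>0$ decay faster than every power of $k$. The structure functions and the slope moments are
\[
S_p^\nu(\ell):=\E\int_0^T\!\!\int_\T|u^\nu(x+\ell,t)-u^\nu(x,t)|^p\,dx\,dt,\qquad
M^\nu_p:=\E\int_0^T\!\!\int_\T|u_x^\nu|^p\,dx\,dt .
\]

\begin{theorem}\label{thm2}
Let $u_0$ be given by \eqref{gauss}, and let $T,p,\eta>0$. There are $C,\ell_0>0$ such that, whenever $0<\nu^{3/5}\le\ell\le\ell_0$,
\[
C^{-1}\ell^{\zeta_p+\eta}\le S_p^\nu(\ell)\le C\ell^{\zeta_p-\eta},\qquad
C^{-1}\nu^{-\xi_p+\eta}\le M_p^\nu\le C\nu^{-\xi_p-\eta}.
\]
\end{theorem}

The exponents do not depend on $T$, $\gamma$, $\bar u$ or $(b_k)$. Since the data are smooth, the scaling is created by the equation. The formula for $\zeta_p$ has the form proposed by Parisi and Frisch for turbulence \cite{Fr}, and $\xi_p$ is what Nelkin's argument \cite{Ne} predicts from it. A competition among singularities of all orders was proposed by Berry \cite{Be} for random caustics. As there, the higher branches come from rare samples: almost every sample satisfies \eqref{Hn} with $n=2$. We do not treat the forced equation or the real line, and we do not determine possible corrections smaller than a power.

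The proofs do not rely on a rate of convergence to the inviscid solution. A small error in the pressure shifts later cusps in time, and the shift may exceed their duration. We therefore define the breaking times using the pressure of the viscous solution itself. The energy in a dyadic band of slopes is then comparable to the measure of the set of particles that are about to break, up to an explicit viscous error. This error is sublinear in the quantity being estimated, which closes the argument.

\emph{Outline of the paper:} Section~\ref{sec2} constructs the breaking-time function. Section~\ref{sec3} states the band estimate and deduces Theorem~\ref{thm1} from it. The band estimate is proved in Section~\ref{sec4}, and Theorem~\ref{thm2} in Section~\ref{sec5}. The Appendix contains two maximum principle arguments and the Gaussian estimates.

\section{Construction of the breaking-time function}\label{sec2}

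\subsection{Preliminaries}
We drop the superscript $\nu$. Replacing $u$ by $u(x-\gamma t,t)+\gamma$, we assume from now on that $\gamma=0$. For $A\ge1$, the function $A^{-1}u(x,t/A)$ solves \eqref{CH} on $[0,AT]$ with viscosity $\nu/A$. We may therefore use the normalization
\begin{equation}\label{norm}
\|u_0\|_{C^2}\le1,\qquad T\ge1,\qquad 0<\nu\le1 .
\end{equation}
Suppose that $m_0$ has at most $Z$ zeros, where $1\le Z<\infty$, and fix $0<\theta\le1/20$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\theta$, and
\[
K\ \text{ denotes a number of the form }(Ze^T)^C .
\]
These may change from line to line. A hypothesis such as $\nu\le1/K$ or $\lambda\ge C$ refers to a sufficiently large constant of the indicated type.

Set
\[
w:=-u_x,\qquad m:=u-u_{xx},\qquad F:=u^2-P,\qquad \LL:=\partial_t+u\partial_x-\nu\partial_x^2 .
\]
Differentiating \eqref{CH} gives
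\begin{equation}\label{eqs}
\LL w=\tfrac12w^2-F,\qquad \LL m=2wm,\qquad w_x=m-u .
\end{equation}
The $H^1$ norm of $u$ is nonincreasing, so
\begin{equation}\label{energy}
\|w\|_{L^2}+|u|+|P|+|P_x|+|F|\le C .
\end{equation}
By the maximum principle there are absolute constants $C_0,c_0>0$ such that
\[
h:=w+C_0\ge1\ \text{ for all }t,\qquad w\le C\ \text{ for }t\le2c_0 .
\]

The equation for $m$ is linear and parabolic with smooth coefficients. By Sturm's theorem \cite{An}, the number of sign changes of $m(\cdot,t)$ does not increase. Hence, at each time, $\T$ splits into at most $Z$ arcs, on each of which either $w_x\ge-C$ throughout or $w_x\le C$ throughout. We use this in two ways.

First, let $f$ be Lipschitz, and suppose that $\T$ splits into at most $Z$ arcs on each of which $f'\ge-\kappa$ or $f'\le\kappa$, with $\kappa\ge0$. On each arc $|f'|\le\pm f'+2\kappa$. Therefore, for every interval $J$,
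\begin{equation}\label{cross}
\int_{\{f\in J\}}|f'|\le Z|J|+2\kappa\,|\{f\in J\}| .
\end{equation}
Second, define
\[
N_\lambda(t):=|\{x:\lambda\le w(x,t)\le4\lambda\}|,\qquad Y_\lambda(t):=\int_\T(w-\lambda)_+(w+5\lambda)\,dx .
\]
One of the arcs meets $\{w\ge\lambda\}$ in measure at least $N_\lambda/Z$. On the convex hull of this intersection, $w\ge\lambda-C$. So for $\lambda\ge C$,
\begin{equation}\label{interval}
w(\cdot,t)\ge\lambda/2\quad\text{on an interval of length }N_\lambda(t)/Z .
\end{equation}

\subsection{Pointwise bounds for the momentum}
We introduce a majorant $\Lambda\ge h$ that cannot decrease quickly:
\begin{equation}\label{Lambda}
\frac1{\Lambda(t)}:=\min_{0\le s\le t}\Big(\frac1{\|h(\cdot,s)\|_{L^\infty}}+t-s\Big),\qquad B(t):=\sqrt{\nu\Lambda(t)^3}.
\end{equation}
The quantity $B$ is the energy of a viscous layer of slope $\Lambda$. The next two lemmas are proved in the Appendix.

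\begin{lemma}\label{mp1}
For all $x$ and $t$,
\begin{equation}\label{grad}
|m|+|w_x|\le C\nu^{-1/2}\Lambda^{1/2+\theta}h^{1-\theta}.
\end{equation}
For $\lambda\ge C_0$,
\begin{equation}\label{BY}
B(t)\le C\sqrt{\nu\lambda^3}+C\sup\{Y_\lambda(s):s\ge0,\ t-1/\lambda\le s\le t\}.
\end{equation}
In particular $B\le C$, that is, $\Lambda\le C\nu^{-1/3}$.
\end{lemma}

\begin{lemma}\label{mp2}
Let $\nu\le1/K$ and $0<t\le T+3$. At every point where $h\le\nu^{-1/8}$,
\[
|m|\le Kh^4,\qquad |m_x|\le K\nu^{-1/2}h^{9/2}(1+t^{-1/2}).
\]
\end{lemma}

For fixed $\nu$, Lemma~\ref{mp1} bounds $u$ a priori in $W^{2,\infty}$. This also justifies global existence.

\subsection{Breaking times}
Let $X(a,t)$ be the flow of $u$, with $X(a,0)=a$. Define $R(a,t)$ by the linear problem
\begin{equation}\label{R}
R_{tt}=\tfrac12F(X,t)R,\qquad R(a,0)=1,\qquad R_t(a,0)=\tfrac12u_0'(a).
\end{equation}
Let $\tau(a)$ be the first zero of $R(a,\cdot)$ in $(0,T+2]$, and put $\tau(a)=T+2$ if there is none. By \eqref{energy},
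\begin{equation}\label{Rbd}
K^{-1}\le|R|+|R_t|\le K\qquad(0\le t\le T+3).
\end{equation}
The zeros are therefore simple. So $\tau$ is continuous, and smooth where $\tau<T+2$. After decreasing $c_0$, we have $\tau>2c_0$.

For $\nu=0$ one has $R=\sqrt{X_a}$, which is the usual linearization of the Riccati equation for the slope. The link between inviscid breaking and the zeros of $m_0$ goes back to McKean \cite{Mc}; see also \cite{LLY}. We need a quantitative version for $\nu>0$.

\begin{proposition}\label{tau}
Let $\nu\le1/K$ and $\lambda_1:=\nu^{-1/9}$.

\emph{(i)} Let $0\le t\le T$ and $w=w(X(a,t),t)$. If $C\le w\le\lambda_1$, or if $4/\lambda_1\le\tau(a)-t\le1/C$, then $w>0$ and
\begin{equation}\label{match}
K^{-1}\le w^2X_a\le K,\qquad \Big|t+\frac2w-\tau(a)\Big|\le K\nu^{1/3}+C\min\Big\{\frac1w,\tau(a)-t\Big\}^3 .
\end{equation}

\emph{(ii)} The function $\tau$ is Lipschitz. Where $\tau<T+2$,
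\begin{equation}\label{dtau}
\big|2R_t(a,\tau(a))^2\,\tau'(a)+m_0(a)\big|\le K\nu^{1/3}.
\end{equation}
For every interval $J\subset(-\infty,T+2)$,
\begin{equation}\label{push}
\int_{\{\tau\in J\}}|m_0|\,da\le K(|J|+\nu^{1/3}).
\end{equation}
\end{proposition}

\begin{proof}
Fix $a$ and evaluate all functions along $X(a,t)$. Let $s_1$ be the first time in $[0,T+3]$ at which $w=\lambda_1$, or $s_1=T+3$ if there is none.

Step 1: The slope along a trajectory. We have $\dot w=w^2/2-F+\nu w_{xx}$ and $w_{xx}=m_x+w$. By Lemma~\ref{mp2},
\begin{equation}\label{visc}
|\nu w_{xx}|\le K\nu^{1/2}h^{9/2}(1+t^{-1/2})\qquad\text{whenever }w\le\lambda_1 .
\end{equation}
If $C\le w\le\lambda_1$, then $t>2c_0$ and the right side is at most $K\nu^{2/9}w^2$. Hence $\dot w\ge w^2/4$ in this range. It follows that $w>\lambda_1$ on $(s_1,T+3]$, and that
\begin{equation}\label{hint}
\int_0^{s_1}h^j(1+t^{-1/2})\,dt\le K\lambda_1^{j-1}\qquad(2\le j\le4).
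\end{equation}
Let $\rho:=\sqrt{X_a}$, so that $\rho_t=-w\rho/2$. Then
\[
\partial_t\log(\rho h)=\frac{-C_0w/2-F+\nu w_{xx}}h .
\]
By \eqref{visc} and \eqref{hint}, $K^{-1}\le\rho h\le K$ on $[0,s_1]$.

Step 2: Comparison of $\rho$ and $R$. We have $\rho_{tt}=\frac12(F-\nu w_{xx})\rho$. The Wronskian $\omega:=\rho_tR-\rho R_t$ vanishes at $t=0$, and
\[
\omega_t=-\tfrac12\nu w_{xx}\rho R,\qquad (R/\rho)_t=-\omega/\rho^2 .
\]
As long as $t\le s_1$ and $1/2\le R/\rho\le2$, Step 1 gives
\begin{equation}\label{omega}
|\omega|\le K\nu^{1/2}\lambda_1^{3/2}=K\nu^{1/3},\qquad |R/\rho-1|\le K\nu^{1/3}\lambda_1=K\nu^{2/9}.
\end{equation}
By continuity these bounds hold on all of $[0,s_1]$. In particular $R>0$ there, and
\begin{equation}\label{wd}
|w+2R_t/R|=2|\omega|/(\rho R)\le K\nu^{1/3}h^2\le1 .
\end{equation}

Step 3: Proof of (i). The ratio $d:=-R/R_t$ solves $d_t=-1+Fd^2/2$. So if $0<d(t)\le c$, the next zero of $R$ is at $t+d+O(d^3)$. Conversely, if $R$ vanishes at $t+\sigma$ with $0<\sigma\le c$, then $d(t)=\sigma+O(\sigma^3)$.

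If $t\le s_1$ and one of $w$, $2/d$ exceeds $C$, then by \eqref{wd} both are comparable to $h$, and $|2/w-d|\le K\nu^{1/3}$. Applying this at $t=s_1$, we find
\begin{equation}\label{s1}
0<\tau(a)-s_1<4/\lambda_1\qquad\text{if }\tau(a)<T+2 .
\end{equation}
Each hypothesis in (i) implies $t\le s_1$, by Step 1 or by \eqref{s1}. Now \eqref{match} follows from the preceding observations and the bounds for $\rho h$.

Step 4: Proof of (ii). Let $\tau(a)<T+2$ and $W:=2(RR_{ta}-R_tR_a)$. Then
\[
W(0)=u_0'',\qquad W(\tau)=2R_t^2\tau',\qquad W_t=F_x\rho^2R^2=-(2uw+P_x)\rho^2R^2 .
\]
Since $\dot u=-P_x+\nu u_{xx}$, we obtain
\[
(W-u\rho^2R^2)_t=2u\rho R\,\omega-\nu u_{xx}\rho^2R^2 .
\]
On $[0,s_1]$ the right side is $O(K\nu^{1/3})$, by \eqref{omega} and Lemma~\ref{mp2}. At $t=0$ we have $W-u\rho^2R^2=-m_0$. At $t=s_1$ we have $|u|\rho^2R^2\le K\lambda_1^{-4}$.

On $[s_1,\tau]$ we have $|R|\le K/\lambda_1$, by \eqref{Rbd} and \eqref{s1}. There $w>0$ and $w\rho^2=-(\rho^2)_t$. Thus $|W(\tau)-W(s_1)|\le K\lambda_1^{-2}\rho(s_1)^2\le K\lambda_1^{-4}$. Since $\lambda_1^{-4}\le\nu^{1/3}$, this proves \eqref{dtau}.

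By \eqref{Rbd} and \eqref{dtau}, $\tau$ is Lipschitz, and \eqref{cross} applies to $f=\tau$ with $\kappa=K\nu^{1/3}$. Also $|m_0|\le K|\tau'|+K\nu^{1/3}$ on $\{\tau\in J\}$. This gives \eqref{push}.
\end{proof}

\section{Global estimates uniform in the viscosity}\label{sec3}

\subsection{Energy in a band of slopes}
For $0\le t\le T$ define
\[
\Delta_\lambda(t):=\Big|\Big\{a:0\le\tau(a)-t\le\frac3\lambda\Big\}\Big|,\qquad
\Delta^-_\lambda(t):=\Big|\Big\{a:\frac1\lambda\le\tau(a)-t\le\frac3{2\lambda}\Big\}\Big| .
\]
With $b:=(1+2\theta)/3$, the viscous error is measured by
\begin{equation}\label{D}
D(t):=\nu^{1/2}\int_0^t\frac{\Lambda(s)^{1/2+\theta}}{(t-s)^{1-\theta}}\,ds
=\nu^{(1-\theta)/3}\int_0^t\frac{B(s)^b}{(t-s)^{1-\theta}}\,ds .
\end{equation}
We call $\lambda$ \emph{admissible} if $C\le\lambda\le\nu^{-1/3}/K$. This forces $\nu\le1/K$.

\begin{proposition}\label{band}
For admissible $\lambda$ and $0\le t\le T$,
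\[
K^{-1}\Delta_\lambda^-(t)-K\lambda D(t)\le\lambda^2N_\lambda(t)\le K\Delta_\lambda(t)+K\lambda D(t).
\]
\end{proposition}

The proof is postponed to Section~\ref{sec4}. Let $e_\lambda(s):=\frac\lambda4e^{-\lambda s/4}\one_{s>0}$. In convolutions, functions on $[0,T]$ are extended by zero.

\begin{proposition}\label{master}
For admissible $\lambda$, we have on $[0,T]$
\begin{equation}\label{m1}
Y_\lambda+B\le K\big(\sqrt{\nu\lambda^3}+e_\lambda*\Delta_\lambda+\lambda\,e_\lambda*D\big).
\end{equation}
Moreover, for $1\le r<\infty$,
\begin{equation}\label{m2}
\big\|\big(Y_\lambda+B-K\lambda^{2\theta}\sqrt{\nu\lambda^3}\big)_+\big\|_{L^r(0,T)}\le K\|\Delta_\lambda\|_{L^r(0,T)} .
\end{equation}
\end{proposition}

\begin{proof}
For a smooth function $\beta(t,w)$, \eqref{eqs} gives
\begin{equation}\label{entropy}
\frac d{dt}\int_\T\beta\,dx=\int_\T\big[\beta_t+(\tfrac12w^2-F)\beta_w-w\beta\big]dx-\nu\int_\T\beta_{ww}w_x^2\,dx .
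\end{equation}
Apply this to smooth convex approximations of $\beta=(w-\lambda)_+(w+5\lambda)$. We get
\[
Y_\lambda'\le\int_{\{w>\lambda\}}(5\lambda^2w-2\lambda w^2+Cw)\,dx .
\]
For $w\ge4\lambda$ the integrand is at most $-\lambda w^2/2\le-\lambda\beta/4$. Hence $Y_\lambda'\le-\frac\lambda4Y_\lambda+C\lambda^3N_\lambda$. As $Y_\lambda(0)=0$, it follows that $Y_\lambda\le Ce_\lambda*(\lambda^2N_\lambda)$. For $f\ge0$ and $t-1/\lambda\le s\le t$ we have $e_\lambda*f(s)\le2\,e_\lambda*f(t)$. So \eqref{BY} and Proposition~\ref{band} yield \eqref{m1}.

Let $\varphi$ be the probability density proportional to $s^{\theta-1}\one_{(0,T)}$. Since $3(1-b)/2=1-\theta$ and $1/(1-b)\le2$, Young's inequality for products gives
\[
K\lambda D\le K'\lambda^\theta\big(\sqrt{\nu\lambda^3}\big)^{1-b}\,\varphi*B^b\le K''\lambda^{2\theta}\sqrt{\nu\lambda^3}+\tfrac12\,\varphi*B,
\]
with $K',K''$ of the same type as $K$. Put $G:=Y_\lambda+B$. For a suitable $G_0=K\lambda^{2\theta}\sqrt{\nu\lambda^3}$, \eqref{m1} now implies
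\[
G\le\tfrac12G_0+Ke_\lambda*\Delta_\lambda+\tfrac12\,e_\lambda*\varphi*G .
\]
Therefore $(G-G_0)_+\le Ke_\lambda*\Delta_\lambda+\frac12e_\lambda*\varphi*(G-G_0)_+$. Taking $L^r$ norms and absorbing the last term proves \eqref{m2}.
\end{proof}

\subsection{Bootstrap argument}
In the rest of this section we assume \eqref{Hn} and take $\theta=1/20$. Constants may now depend on $u_0$, $n$ and $T$.

Cover $\T$ by finitely many intervals, on each of which $|m_0^{(j)}|\ge c$ for some $j\le n-1$. If $j\ge1$, such an interval contains at most $j$ zeros of $m_0$, and it meets $\{|m_0|\le z\}$ in measure at most $Cz^{1/j}$; see \cite{CCW}. Hence
\begin{equation}\label{sub}
Z\le C,\qquad \Phi(z):=|\{|m_0|\le z\}|\le Cz^{1/(n-1)} .
\end{equation}
These bounds are uniform in a $C^{n+1}$ neighborhood of $u_0$. So are the constants in the next two results, which depend on the normalized datum only through \eqref{sub}.

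Split $\{\tau\in J\}$ according to whether $|m_0|\le|J|^{1-1/n}$. By \eqref{push} and \eqref{sub},
\begin{equation}\label{level}
|\{\tau\in J\}|\le C|J|^{1/n}\qquad\text{for intervals }J\subset(-\infty,T+2)\text{ with }|J|\ge\nu^{1/3}.
\end{equation}

\begin{proposition}\label{boot}
Let $\ve_0:=\nu^{n/(3n+2)}$. For small $\nu$, $0\le t\le T$ and $\mu>0$,
\[
D(t)\le C\ve_0^{1+1/n},\qquad \Lambda(t)\le C/\ve_0,\qquad |\{|u_x(\cdot,t)|>\mu\}|\le C\mu^{-2-1/n}.
\]
\end{proposition}

\begin{proof}
Define $\ve_*\ge\ve_0$ by $\ve_*^{1+1/n}=\max\{\ve_0^{1+1/n},\sup_{[0,T]}D\}$. Since $B\le C$, we have $\ve_*\to0$ as $\nu\to0$.

For $\ve_*\le\ve\le c$ the number $\lambda=1/\ve$ is admissible, and $\sqrt{\nu\lambda^3}\le\ve_0^{1+1/n}/\ve$. By \eqref{m1} and \eqref{level},
\begin{equation}\label{b1}
Y_{1/\ve}+B\le Ce_{1/\ve}*\Delta_{1/\ve}+C\ve_*^{1+1/n}/\ve\le C\ve^{1/n}.
\end{equation}
In particular $B\le C\ve_*^{1/n}$.

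Time averages of $B$ are smaller. Let $I\subset[0,T]$ be an interval of length at most $\sigma$, where $\ve\le\sigma\le2T$. By Fubini's theorem and \eqref{level}, the integral of $\Delta_{1/\ve}$ over any translate of $I$ is at most $C\ve\sigma^{1/n}$. Given $\sigma\in[\ve_*,2T]$, choose $\ve^2=\ve_*^{1+1/n}\sigma^{1-1/n}$. Then $\ve_*\le\ve\le\min\{\sigma,c\}$, and the first inequality in \eqref{b1} gives
\[
\frac1\sigma\int_IB\,dt\le C\ve_*^{1/n}\Big(\frac{\ve_*}\sigma\Big)^{(1-1/n)/2}\le C\ve_*^{1/n}\Big(\frac{\ve_*}\sigma\Big)^{1/4}.
\]

Split the integral \eqref{D} into the part $t-s\le\ve_*$ and the dyadic parts $t-s\sim2^j\ve_*$. By Jensen's inequality,
\[
D(t)\le C\nu^{(1-\theta)/3}\ve_*^{\theta+b/n}\sum_{j\ge0}2^{j(\theta-b/4)}
\le C\ve_*^{1+1/n}\Big(\frac{\ve_0}{\ve_*}\Big)^{(1-\theta)(3n+2)/(3n)} .
\]
The sum converges because $b/4=11/120>\theta$. By the definition of $\ve_*$, this implies $\ve_*\le C\ve_0$, which is the first claim.

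Next, $\nu\Lambda^3=B^2\le C\ve_0^{2/n}$ gives the second claim. For $C\le\mu\le2/\ve_*$, the third follows from \eqref{b1} and $\mu^2|\{w>\mu\}|\le4Y_{\mu/2}$. It extends to larger $\mu$ because $w\le C/\ve_*$, and it is trivial for $\mu\le C$.
\end{proof}

The next lemma shows that the cusps described in the Introduction do form in the viscous flow.

\begin{lemma}\label{cusp}
Given $C_*>0$, there are $C,c>0$ with the following property. Suppose that
\[
C\nu^{1/(3n+2)}\le\delta\le c,\qquad \tau(a_0)\le T,\qquad |m_0|\le C_*\delta^{n-1}\ \text{ on }[a_0,a_0+\delta].
\]
Then, for all $t$ in a subinterval of $[0,T]$ of length $c\delta^n$, we have $w(\cdot,t)\ge c\delta^{-n}$ on an interval of length $c\delta^{2n+1}$.
\end{lemma}

\begin{proof}
Since $\nu^{1/3}\le\delta^n$, \eqref{dtau} gives $|\tau-\tau(a_0)|\le C_1\delta^n$ on $[a_0,a_0+\delta]$, for some $C_1\ge1$. The number $\lambda:=1/(8C_1\delta^n)$ is admissible. If $\frac9{8\lambda}\le\tau(a_0)-t\le\frac{11}{8\lambda}$, then $t\in[0,T]$ and $\Delta_\lambda^-(t)\ge\delta$. Propositions~\ref{band} and~\ref{boot} give
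\[
\lambda^2N_\lambda(t)\ge c_1\delta-C_2\delta^{-n}\ve_0^{1+1/n}\ge c_1\delta/2,
\]
provided that $\delta/\ve_0^{1/n}$ is large. We conclude by \eqref{interval}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
By Lemma~\ref{mp1}, it suffices to consider small $\nu$.

Step 1: Upper bounds. The slope bound in \eqref{unif} is part of Proposition~\ref{boot}. For an interval $I$, the same proposition gives
\[
\int_I|u_x|\,dx\le\int_0^\infty\min\{|I|,C\mu^{-2-1/n}\}\,d\mu\le C|I|^{\alpha_n}.
\]
This proves \eqref{unif}. For $n=2$, interpolation between the two bounds gives the upper bound in \eqref{sharp}.

Step 2: If $T>T_*$, then $\min\tau\le T$ for small $\nu$. Suppose instead that $\tau>T$ everywhere, along a sequence $\nu\to0$. Fix a large $L$ with $T_*+3/L<T$. If $w$ took the value $L$ at a time $t\le T_*$, then \eqref{match} would give a point with $\tau\le t+3/L<T$. Hence $|u^\nu_x|\le L$ on $[0,T_*]$ along the sequence. The standard $H^1$ estimate for the difference of two solutions shows that $u^\nu$ converges to the smooth inviscid solution at each $t<T_*$. The slope of that solution is then bounded on $[0,T_*)$, a contradiction.

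Step 3: Lower bounds. Let $n=2$, $T>T_*$, and let $a_0$ minimize $\tau$. Then $\tau'(a_0)=0$, so $|m_0(a_0)|\le C\nu^{1/3}$ by \eqref{dtau}. Thus Lemma~\ref{cusp} applies for every $\delta\in[C\nu^{1/8},c]$. At some time in $[0,T]$ there are two points at distance $c\delta^5$ where the values of $u^\nu$ differ by at least $c^2\delta^3$.

The choice $\delta=C\nu^{1/8}$ gives the lower bound in \eqref{sharp}. If we fix $\delta$ and let $\nu\to0$, we find such pairs of points for every uniform limit point and every small $\delta$. This proves the last assertion. \qed

\section{Proof of the band estimate}\label{sec4}

We prove Proposition~\ref{band}. Put $\ve:=1/(2\lambda)$, so that $K\nu^{1/3}\le\ve\le1/C$ and
\[
\lambda\le w\le4\lambda\iff\ve\le2/w\le4\ve .
\]
If $t\le c_0$, then $N_\lambda(t)=\Delta^-_\lambda(t)=0$ and there is nothing to prove. Let $t>c_0$ and $\sigma_1:=10/\lambda_1=10\nu^{1/9}$. Set
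\[
s_0:=t\ \text{ if }\ve\ge\sigma_1,\qquad s_0:=t-\sigma_1\ \text{ if }\ve<\sigma_1 .
\]
Up to time $s_0$ we use trajectories. After it we use \eqref{entropy}, with test functions of the predicted breaking time $\Theta:=s+2/w$.

\subsection{Test functions}
Choose smooth nonincreasing functions $\psi_\pm:\mathbb R\to[0,1]$. Let $\psi_+=1$ on $(-\infty,3/2]$ and $\psi_+=0$ on $[2,\infty)$. Let $\psi_-=1$ on $(-\infty,1]$ and $\psi_-=0$ on $[3/2,\infty)$. For $s_0\le s\le t$ and a large absolute constant $C_3$, define
\[
\chi_\pm(s,\Theta):=\psi_\pm\bigg(\frac{|\Theta-t-\frac52\ve|\mp C_3\sigma_1^2(t-s)}\ve\bigg),\qquad
\beta_\pm(s,w):=w^2\chi_\pm\Big(s,s+\frac2w\Big)\one_{w>0}.
\]
Since $C_3\sigma_1^3\le\ve/10$, the functions $\chi_\pm$ vanish unless $0.4\,\ve\le\Theta-t\le4.6\,\ve$. Hence $\beta_\pm$ are smooth and compactly supported in $w>0$. Also $\chi_-=1$ for $|\Theta-t-\frac52\ve|\le0.9\,\ve$.

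Let $I_\pm(s):=\int_\T\beta_\pm(s,w(x,s))\,dx$. At the final time,
\begin{equation}\label{final}
\tfrac1{16}I_-(t)\le\lambda^2N_\lambda(t)\le I_+(t).
\end{equation}

\begin{lemma}\label{init}
We have $I_+(s_0)\le K\Delta_\lambda(t)$ and $I_-(s_0)\ge K^{-1}\Delta^-_\lambda(t)$.
\end{lemma}

\begin{proof}
Write $I_\pm(s_0)=\int w^2X_a\,\chi_\pm\,da$. Where $\beta_+\ne0$, we have $2/w\ge t-s_0+0.4\,\ve\ge4/\lambda_1$ and $2/w\le\sigma_1+5\ve$. So the first hypothesis of Proposition~\ref{tau}(i) holds at time $s_0$. For the labels counted by $\Delta^-_\lambda(t)$, we have $2\ve\le\tau-t\le3\ve$. Hence $\sigma_1\le\tau-s_0\le\sigma_1+3\ve$, and the second hypothesis holds.

In both cases $K^{-1}\le w^2X_a\le K$, and
\[
|\Theta-\tau(a)|\le K\nu^{1/3}+C(\sigma_1+5\ve)^3\le\ve/10 .
\]
In the first case this gives $0\le\tau(a)-t\le5\ve\le3/\lambda$. In the second it gives $\chi_-=1$.
\end{proof}

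\subsection{The viscous error}

\begin{lemma}\label{evol}
If $s_0<t$, then for $s_0\le s<t$,
\[
\pm I_\pm'(s)\le I_\pm(s)+K\lambda\,\nu^{1/2}\Lambda(s)^{1/2+\theta}(t-s)^{\theta-1}.
\]
\end{lemma}

\begin{proof}
Here $\ve<\sigma_1$, so $2/w\le6\sigma_1$ on the support of $\beta=\beta_\pm$. With $\chi=\chi_\pm$, a direct computation gives
\[
\beta_s+(\tfrac12w^2-F)\beta_w-w\beta=w^2\chi_s+2F\chi_\Theta-2Fw\chi .
\]
By construction $\pm\chi_s=-C_3\sigma_1^2|\chi_\Theta|$. Thus $\pm(w^2\chi_s+2F\chi_\Theta)\le0$ if $C_3$ is large. Also $|2Fw\chi|\le\beta$. It remains to estimate the last term of \eqref{entropy}.

Put $\sigma:=t-s+\ve\le2\sigma_1$. The function $\beta(s,\cdot)$ is supported in an interval $J$ of length at most $C\ve/\sigma^2$, on which $w$ is comparable to $1/\sigma$. Moreover $|\beta_{ww}|\le C\sigma^2/\ve^2$. By \eqref{energy}, $|\{w\in J\}|\le C\sigma^2$. Since $\sigma^4\le C\nu^{4/9}\le\ve$, \eqref{cross} gives
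\[
\int_{\{w\in J\}}|w_x|\,dx\le CZ\ve/\sigma^2+C\sigma^2\le K\ve/\sigma^2 .
\]
We bound the other factor $|w_x|$ by \eqref{grad} and obtain
\[
\nu\int_\T|\beta_{ww}|w_x^2\,dx\le K\nu\cdot\frac{\sigma^2}{\ve^2}\cdot\nu^{-1/2}\Lambda^{1/2+\theta}\sigma^{\theta-1}\cdot\frac\ve{\sigma^2}.
\]
As $\sigma\ge t-s$, the lemma follows.
\end{proof}

Gronwall's inequality on $[s_0,t]$ now gives
\[
I_+(t)\le2I_+(s_0)+K\lambda D(t),\qquad I_-(t)\ge\tfrac12I_-(s_0)-K\lambda D(t).
\]
Together with \eqref{final} and Lemma~\ref{init}, this proves Proposition~\ref{band}. \qed

\section{Multifractal scaling for Gaussian data}\label{sec5}

Let $u_0$ be given by \eqref{gauss}. The reduction to $\gamma=0$ only changes $\bar u$. In this section $C$ and $c$ are deterministic and independent of $\nu$ and of all scales. Let $Z$ be one plus the number of zeros of $m_0$, and recall that $\Phi(z)=|\{|m_0|\le z\}|$. The following lemma is proved in the Appendix.

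\begin{lemma}\label{prob}
\emph{(i)} All moments of $Z$ are finite.

\emph{(ii)} Let $j\ge1$ be an integer and $0<s<j$. Then $\sup_{z>0}z^{-s}\Phi(z)^{k_j}$ has a finite moment of some order $q>1$.
\end{lemma}

\subsection{Moments of the energy at large slopes}

\begin{proposition}\label{mom}
Let $V_\mu(t):=|\{|u_x(\cdot,t)|>\mu\}|$. For every integer $n\ge1$ and $0<\eta<1$, there is $C$ such that for all $0<\nu\le1$ and $\mu\ge1$,
\begin{equation}\label{mom1}
\E\int_0^T\one_{\{V_\mu>0\}}\big(\mu^2V_\mu+\sqrt{\nu\mu^3}\big)^{k_n}dt\le C\mu^{-n+\eta}.
\end{equation}
\end{proposition}

\begin{proof}
Normalize each sample as in \eqref{norm}, with $A=1+\|u_0\|_{C^2}$ and time horizon $A(T+1)$. By Lemma~\ref{prob}(i) and Fernique's theorem, every constant $K=(Ze^{A(T+1)})^C$ has finite moments of all orders. Undoing the normalization produces only powers of $A$, which are absorbed in $K$.

Fix $\theta=\min\{1/20,\eta/(4n)\}$. For $n\ge2$ let $s=n-1-\eta/2$ and $\Xi:=1+\sup_zz^{-s}\Phi(z)^{k_{n-1}}$. For $n=1$ let $\Xi:=1$. Denote by $Q(\mu)$ the time integral in \eqref{mom1} for the normalized sample. By H\"older's inequality and Lemma~\ref{prob}(ii), it suffices to prove
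\begin{equation}\label{Q}
Q(\mu)\le K\,\Xi\,\mu^{-n+\eta}\qquad(\mu>0).
\end{equation}

Step 1: For admissible $\lambda$,
\begin{equation}\label{Dmom}
\int\Delta_\lambda^{k_n}\,dt\le K\,\Xi\,\lambda^{-n+\eta/2}.
\end{equation}
For $n=1$ this is Fubini's theorem. Let $n\ge2$, $0<\delta<1$ and $z=K/(\lambda\delta)$. By \eqref{push}, the labels with $|m_0|>z$ contribute at most $\delta/2$ to $\Delta_\lambda(t)$. The contribution of the other labels is at most $\Phi(z)$, and its time integral is at most $3\Phi(z)/\lambda$. Hence
\[
|\{t:\Delta_\lambda>\delta\}|\le\frac3\lambda\,\frac{2\Phi(z)}\delta\,\one_{\{2\Phi(z)\ge\delta\}}
\le\frac3\lambda\Big(\frac{2\Phi(z)}\delta\Big)^{k_{n-1}}\le K\,\Xi\,\lambda^{-1-s}\delta^{-k_{n-1}-s}.
\]
Since $k_{n-1}+s<k_n$, integration against $\delta^{k_n-1}d\delta$ gives \eqref{Dmom}.

Step 2: Proof of \eqref{Q}. By Lemma~\ref{mp1}, $Q(\mu)=0$ unless $\mu\le C\nu^{-1/3}$. With \eqref{energy} this shows that $Q\le K$, so \eqref{Q} holds for $\mu\le K$.

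For the remaining $\mu$, take $\lambda=\mu^{1-2\theta}/K_1$, where $K_1$ is a large constant of type $K$. Then $\lambda$ is admissible and $\lambda\le\mu/2$. Since $(1-2\theta)(3/2+2\theta)<3/2$, the term subtracted in \eqref{m2} is at most $\frac12\sqrt{\nu\mu^3}$. At times when $V_\mu>0$, we have $B\ge\sqrt{\nu\mu^3}$ and $\mu^2V_\mu\le4Y_\lambda$. Thus \eqref{m2} with $r=k_n$ gives $Q(\mu)\le K\int\Delta_\lambda^{k_n}dt$. Now \eqref{Dmom} implies \eqref{Q}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}: upper bounds}
Sums over $\mu$ run through $1,2,4,\dots$. We have $|u_x|\le1+\sum_\mu2\mu\one_{\{|u_x|>\mu\}}$. For a measurable set $E\subset\T$ and $1\le k\le p$,
\[
\|\one_E*\one_{[0,\ell]}\|_{L^p}^p\le|E|\,\ell\,\min\{|E|,\ell\}^{p-1}\le|E|^k\ell^{p+1-k}.
\]
By Minkowski's inequality and \eqref{mom1}, for $p\ge k_n$,
\[
S_p^\nu(\ell)^{1/p}\le C\ell+C\sum_\mu\big(\mu^{p-2k_n-n+\eta}\,\ell^{p+1-k_n}\big)^{1/p}.
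\]
Here $2k_n+n=n^2+2$, and $\eta$ is arbitrarily small. Therefore
\begin{equation}\label{up1}
S_p^\nu(\ell)\le C\ell^{p+1-k_n}\qquad\text{for }k_n\le p<n^2+2 .
\end{equation}
Also \eqref{mom1} gives $\E\int_0^T\mu^2V_\mu\,dt\le C(\nu\mu^3)^{-(k_n-1)/2}\mu^{-n+\eta}$. Multiplying by $\mu^{p-2}$ and summing,
\begin{equation}\label{up2}
M_p^\nu\le C\nu^{-(k_n-1)/2}\qquad\text{for }p<n+2+\tfrac32(k_n-1).
\end{equation}
The bounds \eqref{up1} and \eqref{up2} come arbitrarily close to every corner in \eqref{corners}. H\"older interpolation between consecutive corners, and between $p=0$ and the first corner, proves both upper bounds.

\subsection{Proof of Theorem~\ref{thm2}: lower bounds}
For given $p$, the extrema in \eqref{exps} are attained. It therefore suffices to prove the lower bounds for each branch separately.

Step 1: A reference datum. Fix $n\ge2$ and a large $L$. Cut off the function $-2L\sinh x+x^{n+1}$ in a small neighborhood of $0$. This gives a smooth $v$ with $\|v\|_{H^1}<1$ and $v'(0)<-L$, whose momentum has a zero of order exactly $n-1$ at $0$. Add to this momentum a small multiple of $(1-\cos2\pi x)^n$. By Sard's theorem, the multiple can be chosen so that all other zeros are simple. The resulting datum, still called $v$, keeps these properties and satisfies \eqref{Hn}.

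Let $\mathcal U$ be a small $C^{n+1}$ ball around $v$. For $u_0\in\mathcal U$, the function $F$ is bounded by an absolute constant, and $u_0'<-L$ on a fixed interval $|a|\le a_1$. If $L$ is large, \eqref{R} gives
\begin{equation}\label{early}
\tau(a)\le T/2\qquad(|a|\le a_1).
\end{equation}
One deterministic rescaling normalizes all data in $\mathcal U$, and it preserves \eqref{early}. So \eqref{sub} and Lemma~\ref{cusp} hold on $\mathcal U$ with deterministic constants. Since all $b_k$ are positive, the law of $u_0$ has full support in $C^{n+1}$.

Step 2: The branches $n\ge2$. Consider the events
\[
G_a:=\big\{u_0\in\mathcal U,\ |m_0^{(i)}(a)|\le\delta^{n-1-i}\text{ for }0\le i\le n-2\big\}.
\]
We claim that, after decreasing $a_1$,
\begin{equation}\label{Ga}
\PP(G_a)\ge c\,\delta^{n(n-1)/2}\qquad(|a|\le a_1,\ \delta\le c).
\end{equation}
Write $u_0=u^\flat+u^\sharp$, where $u^\flat$ is the projection on the trigonometric polynomials of degree at most $n$, and split $v$ in the same way. The two parts of $u_0$ are independent, and $u^\flat$ has a continuous positive density. Let $j_a$ be the linear map sending a datum to the derivatives of orders $0,\dots,n-2$ of its momentum at $a$. On these trigonometric polynomials $j_a$ is onto, with a right inverse bounded uniformly in $a$.

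For any $\kappa>0$, we have $\|u^\sharp-v^\sharp\|_{C^{n+1}}\le\kappa$ with positive probability. On this event $|j_a(v^\flat+u^\sharp)|\le C(\kappa+a_1)$, because $j_0v=0$. Fix $\kappa$ and $a_1$ small compared with the radius of $\mathcal U$. Then the set of $u^\flat$ for which $G_a$ holds has volume at least $c\prod_{i=0}^{n-2}\delta^{n-1-i}$. This proves \eqref{Ga}.

By \eqref{sub}, for each sample the set of $a$ for which $G_a$ holds has measure at most $C\delta$. Integrating \eqref{Ga} in $a$, we obtain
\[
\PP\big(G_a\text{ holds for some }|a|\le a_1\big)\ge c\,\delta^{n(n-1)/2-1}.
\]
On this event, Taylor's formula and \eqref{early} show that Lemma~\ref{cusp} applies, provided that $\delta\ge C\nu^{1/(3n+2)}$. Let $\ell=c\delta^{2n+1}$ be half the length of the interval in that lemma. Then
\[
S_p^\nu(\ell)\ge c\,\delta^{n(n-1)/2-1}\cdot\delta^n\cdot\delta^{2n+1}\cdot\delta^{(n+1)p}=c\,\delta^{(n+1)p+n(n+5)/2},
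\qquad M_p^\nu\ge c\,\delta^{-np+n(n+5)/2}.
\]
The first bound covers all $\nu^{3/5}\le\ell\le\ell_0$, since $(2n+1)/(3n+2)>3/5$. In the second we take $\delta=C\nu^{1/(3n+2)}$. These are the $n$-th branches in \eqref{exps}.

Step 3: The branches $0$ and $1$. Work on the event $u_0\in\mathcal U$, with $\mathcal U$ constructed for $n=2$. This event has positive probability. Let $\theta$ be arbitrarily small. Use \eqref{m2} with $r=1$ and $\lambda=\nu^{-1/5}$, and then \eqref{D}. This gives
\[
\|B\|_{L^1(0,T)}\le C\nu^{(1-2\theta)/5},\qquad \|D\|_{L^1(0,T)}\le C\nu^{(1-\theta)/3}\|B\|_{L^1(0,T)}^b\le C\nu^{2/5-\theta}.
\]
By \eqref{early} and $\tau>2c_0$, we have $\int_0^T\Delta^-_\lambda\,dt\ge c/\lambda$. Integrating the lower bound of Proposition~\ref{band}, we find for small $\nu$
\begin{equation}\label{Nlow}
\int_0^TN_\lambda\,dt\ge c\lambda^{-3}\qquad\text{for }C\le\lambda\le\nu^{-1/5+\theta}.
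\end{equation}
Hence $M^\nu_p\ge c\lambda^{p-3}$ in this range. Its two endpoints give the branches $0$ and $1$ of $\xi_p$, up to $O(\theta)$.

By \eqref{interval}, $\int_\T|u(x+\ell)-u(x)|^pdx\ge(\lambda\ell/2)^p(N_\lambda/Z-\ell)$. So \eqref{Nlow} yields
\[
S_p^\nu(\ell)\ge c(\lambda\ell)^p\lambda^{-3}\qquad\text{if }\ell\le c\lambda^{-3}.
\]
A fixed $\lambda$ gives $S_p^\nu(\ell)\ge c\ell^p$. For $\nu^{3/5}\le\ell\le\ell_0$ we may also take $\lambda=\ell^{-1/3+2\theta}$, which gives $S_p^\nu(\ell)\ge c\ell^{1+2p/3+2\theta p}$. This completes the proof of Theorem~\ref{thm2}. \qed

\section{Appendix}

\subsection{Maximum principles}
We return to the conventions of Section~\ref{sec2}. Suppose that $g>|m|$ initially, and that $|m|$ first reaches $g$ at some point. There $\LL(g-|m|)\le0$, so \eqref{eqs} implies
\begin{equation}\label{touch}
(\LL-2w)g\le0,\qquad g/2\le|h_x|\le2g .
\end{equation}
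The second statement uses $g\ge2\|u\|_{L^\infty}$, which our barriers satisfy. The first barrier is in the spirit of Hamilton's gradient estimate for the heat equation \cite{Ha}.

\begin{proof}[Proof of Lemma~\ref{mp1}]
Take $g=C_1\nu^{-1/2}\Lambda^{1/2+\theta}h^{1-\theta}$, and let $t_0$ be a first touching time. The function $1/\Lambda-t$ is continuous and nonincreasing. So $\Lambda(t)\le(\Lambda(t_0)^{-1}+t-t_0)^{-1}$ for $t\le t_0$ near $t_0$. Replacing $\Lambda$ by this smooth majorant preserves the touching, and we may compute with $\Lambda'=-\Lambda^2$. At the touching point,
\[
\frac{(\LL-2w)g}g=-(\tfrac12+\theta)\Lambda+(1-\theta)\frac{w^2/2-F}h-2w+\nu\theta(1-\theta)\frac{h_x^2}{h^2}
\ge-C\Lambda+\frac{\theta(1-\theta)}4C_1^2\Lambda .
\]
For large $C_1$ this contradicts \eqref{touch}, and \eqref{grad} follows.

The bound \eqref{BY} is trivial if $\Lambda(t)\le4\lambda$. Otherwise, let $s$ attain the minimum in \eqref{Lambda}. Then $t-s\le1/\lambda$, and $H:=\|h(\cdot,s)\|_{L^\infty}=\Lambda(s)\ge\Lambda(t)$. By \eqref{grad}, $|h_x(\cdot,s)|\le C\sqrt{H^3/\nu}$. Hence $w-\lambda\ge H/4$ on an interval of length $c\sqrt{\nu/H}$. This gives $Y_\lambda(s)\ge c\sqrt{\nu H^3}\ge cB(t)$. Finally, take $\lambda=C_0$ and use \eqref{energy} to get $B\le C$.
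\end{proof}

\begin{proof}[Proof of Lemma~\ref{mp2}]
Step 1: The bound for $m$. Let $\mu:=\nu^{-1/7}$, $L:=\nu^{-7/10}$ and $\phi(y):=\log(1+e^y)$. Then
\begin{equation}\label{phi}
0<\phi'<1,\qquad y_+\le\phi\le(y_++C)\phi',\qquad \phi''(1+\phi)^2\le C\phi' .
\end{equation}
The numbers $\nu\mu^6$, $\mu^4/L$ and $\nu L\mu^2$ are positive powers of $\nu$. Take
\[
g=g_1+g_2,\qquad g_1:=C_2e^{C_2t}h^4,\qquad g_2:=\mu^4\phi(y),\qquad y:=L(h-\mu)/\mu^4 .
\]
If $h\ge9\mu/8$, then $g_2\ge Lh/9$, while $|m|\le C\nu^{-41/60}h$ by Lemma~\ref{mp1}. So a first touching point has $h<9\mu/8$.

Since $2w^2/h-2w=-2C_0w/h\ge-2C_0$, we have for large $C_2$
\begin{align*}
(\LL-2w)g_1&\ge g_1-12\nu g_1h_x^2/h^2,\\
(\LL-2w)g_2&=L\phi'(\tfrac12w^2-F)-2wg_2-\nu L^2\mu^{-4}\phi''h_x^2 .
\end{align*}
Suppose that $h\le\mu/2$. Then $y\le-\nu^{-1/4}$, so $\phi,\phi',\phi''\le\exp(-\nu^{-1/4})$. Thus $g_2\le1$, and at a touching point $|(\LL-2w)g_2|\le1/4$ and $12\nu h_x^2/h^2\le K\nu\mu^6\le1/2$. Hence $(\LL-2w)g>0$.

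Suppose that $\mu/2\le h\le9\mu/8$. By \eqref{phi}, $g_2\le L\phi'(h/9+1)$. Since $1/2-2/9>1/4$,
\[
L\phi'(\tfrac12w^2-F)-2wg_2\ge\tfrac14L\phi'h^2\ge\tfrac1{16}L\mu^2\phi' .
\]
At a touching point $|h_x|\le2(g_1+g_2)\le K\mu^4(1+\phi)$. The two viscous terms are therefore together at most
\[
K\nu\mu^6g_1+K\nu L^2\mu^4\phi'\le\tfrac12g_1+\tfrac1{32}L\mu^2\phi' .
\]
Again $(\LL-2w)g>0$. Both cases contradict \eqref{touch}. So $|m|<g$, and
\begin{equation}\label{m4}
|m|+|h_x|\le Kh^4\qquad\text{where }h\le\mu/2 .
\end{equation}

Step 2: The bound for $m_x$. Let $\lambda:=h(x_0,t_0)\le\nu^{-1/8}$, and let $X(t)$ be the trajectory through $(x_0,t_0)$. Put $\sigma:=\min\{t_0,c/\lambda\}$ and $r:=\sqrt{\nu\sigma}$. Since $\lambda^4r\le\nu^{1/16}$, \eqref{m4} gives $|h_x|\le1/(10r)$ wherever $h\le5\lambda$.

Let $\bar h(t)$ be the mean of $h$ over $|x-X(t)|\le r$. Then $\bar h(t_0)\le2\lambda$. As long as $\bar h\le3\lambda$, we have $h\le4\lambda$ on this interval, and
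\[
|\bar h'|=\Big|\frac1{2r}\int_{X-r}^{X+r}\big(\tfrac12w^2-F-(u-\dot X)h_x+\nu h_{xx}\big)dx\Big|\le C\lambda^2+\frac1{10\sigma}.
\]
If $c$ is small, continuity shows that $\bar h\le3\lambda$ on $[t_0-\sigma,t_0]$. So $|m|\le K\lambda^4$ in the corresponding tube around $X$.

In the variables $y=(x-X(t))/r$ and $s=(t-t_0)/\sigma$, we have on $(-1,1)\times(-1,0]$
\[
m_s-m_{yy}=-\frac\sigma r(u-\dot X)\,m_y+2\sigma w\,m .
\]
Both coefficients are bounded by $C$. The interior $W^{2,1}_q$ estimate with $q>3$ \cite[Chapter VII]{Li} gives $|m_y(0,0)|\le C\sup|m|$. Thus $|m_x(x_0,t_0)|\le K\lambda^4/r$, as claimed.
\end{proof}

\subsection{Gaussian estimates}

\begin{proof}[Proof of Lemma~\ref{prob}]
(i) This is known \cite{NW}, and we recall the argument. Suppose that $m_0$ has at least $jM$ zeros. Then one of $M$ equal arcs contains $j$ of them, so $|m_0|\le\|m_0\|_{C^j}M^{-j}$ at its endpoints. The variables $m_0(a)$ have uniformly bounded densities. Hence this event has probability at most
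\[
\PP(\|m_0\|_{C^j}>M^{j/2})+CM^{1-j/2}\le C_jM^{1-j/2}.
\]
Since $j$ is arbitrary, (i) follows.

(ii) As a Hermitian matrix, the covariance of $(m_0(a_1),\dots,m_0(a_j))$ dominates a positive multiple of $\big(\sum_{k=1}^je^{2\pi\mathrm ik(a_i-a_l)}\big)_{i,l}$. Vandermonde's formula bounds its determinant from below, and we obtain
\begin{equation}\label{vdm}
\PP\big(|m_0(a_i)|\le z\text{ for all }i\big)\le Cz^j\prod_{i<l}\operatorname{dist}(a_i,a_l)^{-1}.
\end{equation}
Call a $j$-tuple separated if all mutual distances are at least $\delta/(4j)$. If $\Phi(z)>\delta$, the separated tuples in $\{|m_0|\le z\}^j$ have measure at least $(\delta/2)^j$.

Integrate \eqref{vdm} over all separated tuples, in the order $a_j,\dots,a_1$. By H\"older's inequality, the integral in $a_i$ contributes at most $C\delta^{2-i}$ for $i\ge3$, and $C\log(2/\delta)$ for $i=2$. Since $j+(j-1)(j-2)/2=k_j$, Markov's inequality gives
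\[
\PP(\Phi(z)>\delta)\le Cz^j\delta^{-k_j}\log(2/\delta)\qquad(0<\delta<1).
\]
Thus $\E\,\Phi(z)^{qk_j}\le C_qz^j$ for every $q>1$. Choose $q>1$ with $qs<j$. As $\Phi$ is nondecreasing and at most $1$,
\[
\E\sup_{z>0}\big(z^{-s}\Phi(z)^{k_j}\big)^q\le1+C\sum_{i\ge0}2^{-i(j-qs)}<\infty .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).
\bibitem{ACHS} S. J. Armstrong, G. Chen, T. Huang and Y. Shen, \emph{Regularity of structurally stable cusp singularities for two families of quasilinear wave-type equations}, arXiv:2609.12926.
\bibitem{Be} M. V. Berry, \emph{Focusing and twinkling: critical exponents from catastrophes in non-Gaussian random short waves}, J. Phys. A 10 (1977).
\bibitem{Bo} A. Boritchev, \emph{Decaying turbulence in the generalised Burgers equation}, Arch. Ration. Mech. Anal. 214 (2014).
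\bibitem{BC1} A. Bressan and A. Constantin, \emph{Global conservative solutions of the Camassa--Holm equation}, Arch. Ration. Mech. Anal. 183 (2007).
\bibitem{BC2} A. Bressan and A. Constantin, \emph{Global dissipative solutions of the Camassa--Holm equation}, Anal. Appl. 5 (2007).
\bibitem{CH} R. Camassa and D. D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. 71 (1993).
\bibitem{CCW} A. Carbery, M. Christ and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. 12 (1999).
\bibitem{CG} S. Chaturvedi and C. Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, arXiv:2204.01170.
\bibitem{CE} A. Constantin and J. Escher, \emph{Well-posedness, global existence, and blowup phenomena for a periodic quasi-linear hyperbolic equation}, Comm. Pure Appl. Math. 51 (1998).
\bibitem{Fr} U. Frisch, \emph{Turbulence: The Legacy of A. N. Kolmogorov}, Cambridge University Press, 1995.
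\bibitem{Gr} K. Grunert, \emph{Uniqueness of dissipative solutions for the Camassa--Holm equation}, arXiv:2311.15344.
\bibitem{Ha} R. S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).
\bibitem{Ja} G. Jamr\'oz, \emph{On uniqueness of dissipative solutions of the Camassa--Holm equation}, arXiv:1611.00333.
\bibitem{KK} Y. Kim and B. Kwon, \emph{Emergence of cuspons through wave breaking}, arXiv:2610.01109.
\bibitem{KKS} Y. Kim, B. Kwon and W. Shim, \emph{Self-similar cusp formation in a large class of nonlocal transport equations}, arXiv:2611.15174.
\bibitem{KKY} Y. Kim, B. Kwon and J. Yoon, \emph{Sharp regularity of gradient blow-up solutions in the Camassa--Holm equation}, arXiv:2412.00558.
\bibitem{LZ} M. Li and Q. Zhang, \emph{Generic regularity of conservative solutions to Camassa--Holm type equations}, SIAM J. Math. Anal. 49 (2017).
\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
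\bibitem{LLY} S. Liu, Z. Luo and Z. Yin, \emph{A momentum criterion for wave breaking in the Camassa--Holm equation with linear dispersion}, arXiv:2611.41245.
\bibitem{Mc} H. P. McKean, \emph{Breakdown of a shallow water equation}, Asian J. Math. 2 (1998).
\bibitem{Ne} M. Nelkin, \emph{Multifractal scaling of velocity derivatives in turbulence}, Phys. Rev. A 42 (1990).
\bibitem{NW} D. Nualart and M. Wschebor, \emph{Int\'egration par parties dans l'espace de Wiener et approximation du temps local}, Probab. Theory Related Fields 90 (1991).
\bibitem{XZ} Z. Xin and P. Zhang, \emph{On the weak solutions to a shallow water equation}, Comm. Pure Appl. Math. 53 (2000).
\end{thebibliography}

\end{document}
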